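# The endpoint semiclassical $L^p$ estimate at a turning point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koch, Tataru and Zworski proved $L^p$ bounds for quasimodes of Schrödinger operators near a turning point, with a logarithmic loss at $p=2(n+3)/(n+1)$. The loss has since been removed for the Hermite operator. We remove it for arbitrary smooth metrics and potentials in every dimension $n\ge2$, and for general symbols with definite fibre Hessian. The estimate holds in the smaller Lorentz space $L^{p,2}$, and the index $2$ is optimal. We also determine exactly when the estimate holds for indefinite metrics.

## 1. Introduction

Throughout, $n\ge 2$ and
$$
q=\frac{2(n+3)}{n+1},\qquad s=\frac{n-1}{2(n+3)},\qquad \delta_r=\frac12-\frac1r,\qquad 
\mu(r)=\max\Big\{\frac{n-1}{2}\delta_r,\ \frac{2n}{3}\delta_r-\frac16\Big\}.
$$
Thus $\delta_q=1/(n+3)$ and $\mu(q)=s$. We write $\|\cdot\|_{q,b}$ for the norm of the Lorentz space $L^{q,b}$. Recall that $L^{q,2}\subsetneq L^q$.

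On an open set $\Omega\subset\mathbb R^n$ consider
$$
P=-\tfrac12h^2\Delta_g+V. \tag{1.1}
$$
Here $V$ is smooth and real, and $g=(g^{ij}(x))$ is smooth, real, symmetric and invertible. The principal symbol is $\frac12\langle g\xi,\xi\rangle+V$.

A *localized quasimode* is a family $u=u(h)$, supported in a fixed compact subset of $\Omega$, such that
$$
\|u\|_2+h^{-1}\|Pu\|_2=O(1)
$$
and such that, for some $\chi\in C_c^\infty$, we have $u=\chi(hD)u+O_{H^k}(h^k)$ for all $k$.

### Known results

Suppose that $g$ is positive definite and $dV\ne0$. Koch, Tataru and Zworski [KTZ, Theorems 2 and 7], building on Koch and Tataru [KT1], proved that localized quasimodes satisfy $\|u\|_r=O(h^{-\mu(r)})$ for $2\le r\le 2n/(n-2)$, $r\neq q$. At the exponent $q$ they proved
$$
\|u\|_q=O\big(h^{-s}\log^{1/q}(1/h)\big). \tag{1.2}
$$
They left open whether the logarithm is needed. In the remark after their Theorem 7 they also raised the extensions to non-quadratic symbols and to indefinite Hessians.

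For the Hermite operator $-\Delta+|x|^2$, Jeong, Lee and Ryu [JLR] removed the logarithm from the spectral projection bound when $n\ge3$. The case $n=2$ was settled in 2026 by Xie and Zhang [XZ] and, as reported there, independently by Jeong, Lee and Ryu. The proofs in [JLR] and [XZ] use Mehler's formula and separation of variables, respectively.

For general potentials, (1.2) is the best previous bound known to me. Nguyen [N] extended the estimates of [KTZ], with logarithmic factors, to orthonormal systems. Smith and Zworski [SZ] removed a different logarithm, the one in the two-dimensional $L^\infty$ bound, for positive definite $g$.

### New results

**Theorem 1.** *Let $P$ be as in (1.1), with $g$ of any signature. The following are equivalent.*

*(a) $\langle g\nabla V,\nabla V\rangle\neq0$ at every point of $\Omega$ where $V=0$.*

*(b) Every localized quasimode satisfies $\|u\|_{q,2}=O(h^{-s})$.*

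*(c) Every localized quasimode satisfies $\|u\|_q=O(h^{-s-\varepsilon})$ for all $\varepsilon>0$.*

*When these hold, $\|u\|_r=O(h^{-\mu(r)})$ for all $2\le r<2n/(n-2)$.*

For positive definite $g$, condition (a) says that $dV\ne0$ on $\{V=0\}$. So the logarithm in (1.2) is never needed.

The upper bounds follow from a microlocal estimate. Let $m$ be an order function, and let
$$
P=p^w(x,hD)+h\,p_1^w(x,hD),
$$
where $p\in S(m)$ is real and independent of $h$, and $p_1$ is bounded in $S(m)$. Call $z_0=(x_0,\xi_0)$ *admissible* if one of the following holds.

- **(I)** $\partial_\xi p(z_0)=0$, $\partial_xp(z_0)\ne0$, and $\partial_\xi^2p(z_0)$ is definite.
- **(II)** Near $z_0$, $p=\frac12\langle g(x)\xi,\xi\rangle+V(x)$ with $g$ symmetric and invertible, and $\langle g\nabla V,\nabla V\rangle(x_0)\ne0$.
- **(III)** Near $z_0$, $p$ has the same form as in (II), and $V(x_0)\neq0$.

**Theorem 2.** *Let $\chi\in C_c^\infty(\mathbb R^{2n})$, and suppose every point of $\operatorname{supp}\chi$ is admissible. There are $E_0,h_0,C>0$ with the following property. If $|E|\le E_0$, $0<h\le h_0$, $u\in L^2$ and $(P-E)u=f_1+f_2$, then*
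$$
\|\chi^wu\|_{q,2}\le Ch^{-s}\big(\|u\|_2+h^{-1}\|f_1\|_2+h^{-1-s}\|f_2\|_{q',2}\big). \tag{1.3}
$$
*Moreover, for $2\le r<2n/(n-2)$,*
$$
\|\chi^wu\|_r\le C_rh^{-\mu(r)}\big(\|u\|_2+h^{-1}\|(P-E)u\|_2\big). \tag{1.4}
$$

The term $f_2$ makes (1.3) a resolvent-type estimate as well as a quasimode estimate. Section 7 shows that neither the power $h^{-s}$ nor the Lorentz index $2$ on the left can be improved. Non-quadratic symbols with indefinite Hessian are not treated here.

**Corollary 3.** *Let $P=-h^2\Delta_g+V$ on a compact Riemannian manifold without boundary, with $V$ smooth and real. Alternatively, let $P=-h^2\Delta+V$ on $\mathbb R^n$, where $|\partial^\alpha V|\le C_\alpha\langle x\rangle^k$ and $V\ge c\langle x\rangle^k-C$ for some $k,c>0$. If $E_*$ is not a critical value of $V$, then uniformly for $E$ near $E_*$ and small $h$,*
$$
\|\mathbf 1_{[E-h,E+h]}(P)\|_{L^2\to L^{q,2}}\le Ch^{-s}.
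$$

For $V=|x|^2$, rescaling gives $\|\Pi_\lambda\|_{L^2\to L^{q,2}}\lesssim\lambda^{-1/(2(n+3))}$, where $\Pi_\lambda$ is the Hermite projection with eigenvalue $\lambda$. This strengthens the endpoint bounds of [JLR, XZ].

### Method

We decompose the time integral of the propagator dyadically, as [JLR] do for the Hermite operator. Let $S(t,x,y)$ be the classical action. The time integral has caustics where $G=\partial_t^2(tS)$ vanishes.

On the region $t\sim T$, $|G|\sim\sigma T^2$, the kernel bound loses a factor $\sigma^{-1/2}$. The main observation is that the $L^2$ bound gains a factor $\sigma^{1/2}$, because of the identity (3.2) for $G$ along trajectories. The pieces can therefore be summed as operators $L^{r'}\to L^r$ for every $r<4$.

Now $q<4$ exactly when $n\ge2$. This leaves room to sum over $T$ without loss, by the endpoint arguments of Keel and Tao [KeT] and Bak and Seeger [BS].

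We use the standard semiclassical calculus [Z], stationary phase and interpolation. We also use van der Corput's lemma [St, Ch. VIII]: if $\phi$ is real and $|\phi''|\ge\lambda$ on an interval $I$, then
$$
\Big|\int_I e^{i\phi}a\Big|\lesssim\lambda^{-1/2}\big(\sup|a|+\operatorname{Var}a\big).
$$

## 2. The propagator

Fix an admissible point $z_0$, and put $H=\partial_\xi^2p(z_0)$ and $v_0=\partial_\xi p(z_0)$. Put $e=\partial_xp(z_0)$ in case (I), and $e=\nabla V(x_0)$ in cases (II) and (III). Set
$$
\gamma=\langle He,e\rangle .
$$
Then $H$ is invertible, and $\gamma\ne0$ in cases (I) and (II).

Choose a real $p_0\in C_c^\infty(\mathbb R^{2n})$ equal to $p$ near $z_0$, and let $\kappa_t$ be its Hamilton flow. Define
$$
P_0=p_0^w,\qquad U(t)=e^{-it(P_0-E)/h},\qquad A=\tilde\chi^w,
$$
where $\tilde\chi$ is a real cutoff with small support, equal to $1$ near $z_0$. All constants below are uniform for small $E$ and $h$.

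We use the standard short-time parametrix ([KTZ, Proposition 4.2], [Z, §10.2]). For $|t|\le t_0$, the kernel of $AU(t)A$ is, modulo $O_{\mathcal S}(h^\infty)$,
$$
(2\pi h)^{-n}\int e^{\frac ih((x-y)\cdot\eta-t\psi(t,x,\eta))}c(t,x,\eta;h)\,d\eta. \tag{2.1}
$$
All derivatives of $c$ are bounded. Its support in $(x,\eta)$ is as close to $z_0$ as we wish, provided $t_0$ and $\operatorname{supp}\tilde\chi$ are small. The function $x\cdot\eta-t\psi$ generates $\kappa_t$, and the eikonal equation reads
$$
\psi+t\psi_t=p(x,\eta-t\psi_x)-E. \tag{2.2}
$$

We have $\psi_{\eta\eta}(0,x_0,\xi_0)=H$. Hence, for $(t,x,v)$ near $(0,x_0,v_0)$, the function $\eta\mapsto v\cdot\eta-\psi(t,x,\eta)$ has a unique critical point near $\xi_0$. Its critical value $\Sigma(t,x,v)$ is smooth. For $t\ne0$ put
$$
v=\frac{x-y}{t},\qquad S(t,x,y)=t\,\Sigma(t,x,v).
$$
Then $S$ is the action $\int_0^t(\xi\cdot\dot x-p+E)$ of the unique trajectory near $z_0$ that goes from $y$ to $x$ in time $t$. In particular,
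$$
\kappa_t(y,-S_y)=(x,S_x),\qquad S(-t,y,x)=-S(t,x,y). \tag{2.3}
$$

We work in
$$
\mathcal O=\{(t,x,y):0<t<\varepsilon,\ |x-x_0|<\varepsilon,\ |v-v_0|<\varepsilon\}.
$$
The small number $\varepsilon$ is fixed in Section 3, and $t_0$ and $\tilde\chi$ are chosen afterwards. For fixed $(x,y)$, the set of $t$ with $(t,x,y)\in\mathcal O$ is an interval. By the chain rule and the formula $-tS_{xy}=\Sigma_{vv}+t\Sigma_{xv}$, on $\mathcal O$ we have
$$
|\partial_{x,y}^\alpha S|\lesssim t^{1-|\alpha|},\qquad |\det S_{xy}|\sim t^{-n}. \tag{2.4}
$$

Apply stationary phase to (2.1) with large parameter $t/h$, and integrate by parts where $|v-v_0|\ge\varepsilon/2$. For $h\le t\le t_0$, this shows that (2.1) equals
$$
(ht)^{-n/2}e^{iS(t,x,y)/h}\,b(t,x,y;h)+O\big(h^{-n}(t/h)^{-N}\langle v\rangle^{-N}\big) \tag{2.5}
$$
for every $N$. The remainder is compactly supported in $x$. The amplitude $b$ is supported in $\mathcal O$, with compact support for each $t$, and
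$$
|(t\partial_t)^j\partial_{x,y}^\alpha b|\lesssim t^{-|\alpha|}. \tag{2.6}
$$
If $t\ge h^{1/3}/2$, the remainder is $O(h^\infty)$ as an operator $L^{r'}\to L^r$, for $2\le r\le\infty$.

For $0<t\le h$, the kernel is trivially $O(h^{-n})$. So it is $O((ht)^{-n/2})$ for all $0<t\le t_0$. Interpolating with the $L^2$ bound and taking adjoints gives
$$
\|AU(t)A\|_{r'\to r}\lesssim (h|t|)^{-n\delta_r},\qquad 0<|t|\le t_0,\quad 2\le r\le\infty. \tag{2.7}
$$

## 3. The geometry of the caustic

Define
$$
G(t,x,y)=\partial_t^2(tS)=tS_{tt}+2S_t .
$$
In the variable $\tau=1/t$ we have
$$
\partial_\tau^2S=t^3G. \tag{3.1}
$$

In the coordinates $(t,x,v)$, the vector field $t\partial_t$ at fixed $(x,y)$ becomes $\mathcal D=t\partial_t-v\cdot\partial_v$. Therefore
$$
tS_{tt}=\mathcal D(1+\mathcal D)\Sigma,\qquad G=\Gamma(t,x,v),\quad\text{where }\ \Gamma=(2+\mathcal D)(1+\mathcal D)\Sigma .
$$
The function $\Gamma$ is smooth across $t=0$. The parameter $E$ only adds $Et$ to $S$ and $2E$ to $G$.

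For $z$ near $z_0$, let $x_z(t)$ be the position component of $\kappa_t(z)$. Define
$$
F_z(t_1,t_2)=G\big(t_1-t_2,\ x_z(t_1),\ x_z(t_2)\big).
$$
The quotient $(x_z(t_1)-x_z(t_2))/(t_1-t_2)$ is smooth. Hence $F$ extends smoothly in $(z,t_1,t_2)$ across $t_1=t_2$. By (2.3) and the group law,
$$
F_z(t_1,t_2)=F_z(t_2,t_1),\qquad F_{\kappa_t z}(t_1,t_2)=F_z(t_1+t,t_2+t).
$$
Write $F_{ij}=\partial_i\partial_jF_{z_0}(0,0)$. By symmetry, $F_{11}=F_{22}$.

**Lemma 4.** *There is $C_0\geq 1$ such that the following holds for small $\varepsilon$ and $E$. Let $\mathcal O'=\mathcal O\cap\{|v|\le8C_0t\}$ in case (I), and $\mathcal O'=\mathcal O$ in case (II).*

*(i) In cases (I) and (II), on $\mathcal O'$ we have $-G_t/\gamma\ge t/2$, and $|\partial_{x,y}^\alpha G|\lesssim t^{2-2|\alpha|}$ for $|\alpha|\ge1$.*

*(ii) In case (I), $|S_{tt}|\gtrsim t$ on $\mathcal O\cap\{|v|\ge C_0t\}$. In case (III), $|G|\gtrsim1$ on $\mathcal O$.*

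*(iii) In cases (I) and (II),*
$$
F_{12}-\tfrac12F_{11}=\gamma. \tag{3.2}
$$

*Proof in case (I).* Here $v_0=0$. Write $\psi=\psi_0+t\psi_1+t^2\psi_2+O(t^3)$. Equation (2.2) gives
$$
\psi_0=p-E,\qquad 2\psi_1=-p_\xi\cdot p_x,\qquad 3\psi_2=-p_\xi\cdot\partial_x\psi_1+\tfrac12\langle p_{\xi\xi}p_x,p_x\rangle .
$$
At $t=v=0$ the critical point satisfies $p_\xi=0$. Hence $\Sigma_t(0,x,0)=-\psi_1=0$ for every $x$. Taylor expansion in $(t,v)$ thus has the form
$$
\Sigma=\Sigma_0(x)+\Sigma_1(x)\cdot v+\tfrac12\langle B(x)v,v\rangle+t\,\Sigma_2(x)\cdot v+d(x)t^2+R_0 .
$$
Here and below, $R_j$ is a smooth function of $(t,x,v)$ that is $O((|t|+|v|)^3)$.

At $x=x_0$ and $\eta=\xi_0+\theta$, the formulas for $\psi_j$ give
$$
\psi=p(z_0)-E+\tfrac12\big\langle H(\theta-\tfrac t2e),\theta-\tfrac t2e\big\rangle+\tfrac{\gamma}{24}t^2+O((|t|+|\theta|)^3).
$$
Taking the critical value of $v\cdot\eta-\psi$, and using $\Sigma_x=-\psi_x$ at the critical point, we find
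$$
B(x_0)=H^{-1},\qquad \Sigma_2(x_0)=\tfrac12e,\qquad d(x_0)=-\tfrac\gamma{24},\qquad\nabla\Sigma_0(x_0)=-e .
$$
Since $\mathcal D(t^jv^\alpha)=(j-|\alpha|)t^jv^\alpha$,
$$
\begin{aligned}
\Gamma&=2\Sigma_0+2t\,\Sigma_2\cdot v+12d\,t^2+R_1,\\
tG_t&=24d\,t^2+R_2,\\
tS_{tt}&=\langle Bv,v\rangle+6d\,t^2+R_3 .
\end{aligned} \tag{3.3}
$$

As $H$ is definite, the last line gives (ii) for large $C_0$ and small $\varepsilon$. With $C_0$ fixed, the second line gives the first claim of (i) after decreasing $\varepsilon$.

On $\mathcal O'$ we have $\partial_v\Gamma=O(t)$, so $\partial_{x,y}G=O(1)$. For $|\alpha|\ge2$ we have $|\partial^\alpha_{x,y}G|\lesssim t^{-|\alpha|}\le t^{2-2|\alpha|}$. This proves (i).

Finally, $x_{z_0}(t)=x_0-\frac12t^2He+O(t^3)$. Substituting in the first line of (3.3) gives, up to third-order terms,
$$
F_{z_0}(t_1,t_2)-F_{z_0}(0,0)=\gamma t_1^2-\tfrac\gamma2(t_1^2-t_2^2)-\tfrac\gamma2(t_1-t_2)^2=\gamma t_1t_2 .
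$$
This proves (iii).

*Proof in cases (II) and (III).* Absorb $E$ into $V$. We first show that $\Phi=tS$ extends to a smooth function of $(t^2,x,y)$ near $(0,x_0,x_0)$.

Rescale a trajectory by $X(\lambda)=x(t\lambda)$ and $\Xi(\lambda)=t\xi(t\lambda)$, for $0\le\lambda\le1$. The result is a trajectory of $\frac12\langle g\Xi,\Xi\rangle+t^2V$. At $t=0$ and $\Xi(0)=0$, the map $\Xi(0)\mapsto X(1)$ has the invertible derivative $g(X(0))$.

By the implicit function theorem, there is a unique such trajectory from $y$ to $x$ with small $\Xi(0)$, and it depends smoothly on $(t^2,x,y)$. The extension is
$$
\Phi=\int_0^1\big(\tfrac12\langle g(X)\Xi,\Xi\rangle-t^2V(X)\big)\,d\lambda .
$$
Reversing trajectories shows that $\Phi$ is symmetric in $x,y$. Also $\Phi(0,x,y)=O(|x-y|^2)$. It follows that $G=\Phi_{tt}$ is smooth in $(t,x,y)$, even in $t$, and symmetric in $x,y$. This gives the bounds on $\partial_{x,y}^\alpha G$ in (i).

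The Hamilton–Jacobi equation for the action $\Phi/t$ is
$$
t\Phi_t-\Phi+\tfrac12\langle g(x)\Phi_x,\Phi_x\rangle+t^2V(x)=0 .
$$
Differentiating twice in $t$ gives
$$
tG_t+G+\langle g\Phi_x,G_x\rangle+\langle g\Phi_{xt},\Phi_{xt}\rangle+2V(x)=0. \tag{3.4}
$$
Setting $t=0$ and $x=y$ yields $G(0,x,x)=-2V(x)$. This proves (ii) in case (III).

By symmetry, $G_x(0,x_0,x_0)=-e$. Since $\Phi$ is even in $t$, it follows that
$$
\Phi_{xt}=-te+O\big(|t|(|t|+|x-x_0|+|y-x_0|)\big),\qquad \Phi_x(t,x_0,x_0)=-\tfrac12t^2e+O(t^3).
$$
The coefficient of $t^2$ in (3.4) at $x=y=x_0$ is therefore $\frac32G_{tt}(0,x_0,x_0)+\frac12\gamma+\gamma$. Hence $G_{tt}(0,x_0,x_0)=-\gamma$. Since $G_t(0,x,y)=0$, (i) follows.

Now put $y=x_0$, $x=x_{z_0}(t)$ and $F=F_{z_0}$. We have $\dot x=g\Phi_x/t$ and $F(t,t)=-2V(x)$. So (3.4) becomes
$$
t\,\partial_1F(t,0)+F(t,0)-F(t,t)=-\gamma t^2+O(t^3).
$$
Comparing coefficients of $t^2$ gives $\frac32F_{11}-(F_{11}+F_{12})=-\gamma$, which is (3.2). ∎

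The next lemma is the source of the $L^2$ gain near the caustic.

**Lemma 5.** *In cases (I) and (II), there is a neighbourhood $\mathcal N$ of $z_0$ with the following property. For small $T>0$ and $0<\sigma\le1$, put*
$$
\mathcal Z=\{(t,z)\in[T/2,T]\times\mathcal N:\ |F_z(t,0)|\le2\sigma T^2\}.
$$
*Then, for all nonnegative $\mathbf f,\mathbf w\in L^2(\mathbb R^{2n})$,*
$$
\iint_{\mathcal Z}\mathbf f(z)\,\mathbf w(\kappa_tz)\,dz\,dt\lesssim\sigma^{1/2}T\,\|\mathbf f\|_2\|\mathbf w\|_2 .
$$

*Proof.* For measurable $\mathcal Y\subset[T/2,T]\times\mathcal N$, define
$$
M_1(\mathcal Y)=\sup_z|\{t:(t,z)\in\mathcal Y\}|,\qquad M_2(\mathcal Y)=\sup_z|\{t:(t,\kappa_{-t}z)\in\mathcal Y\}| .
$$
Both are at most $T$. Since $\kappa_t$ preserves volume, Cauchy–Schwarz gives
$$
\iint_{\mathcal Y}\mathbf f(z)\mathbf w(\kappa_tz)\,dz\,dt\le (M_1M_2)^{1/2}\|\mathbf f\|_2\|\mathbf w\|_2. \tag{3.5}
$$
Note also that $F_{\kappa_{-t}z}(t,0)=F_z(0,-t)$.

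*Suppose $F_{11}\ne0$.* For $z$ near $z_0$ and small $t$, both $t\mapsto F_z(t,0)$ and $t\mapsto F_z(0,-t)$ have second derivative bounded away from zero. Their sublevel sets at height $2\sigma T^2$ therefore have measure $O(\sigma^{1/2}T)$. Thus $M_1(\mathcal Z),M_2(\mathcal Z)\lesssim\sigma^{1/2}T$, and (3.5) gives the claim.

*Suppose $F_{11}=0$.* Then $F_{12}=\gamma\ne0$ by (3.2). By symmetry, $(\partial_1-\partial_2)F_z$ vanishes on the diagonal for every $z$. Its $t_1$-derivative is close to $-\gamma$. Hence
$$
|(\partial_1-\partial_2)F_z(t,0)|\ge|\gamma|t/2 .
$$
So $\mathcal Z=\mathcal Z_1\cup\mathcal Z_2$, where $\mathcal Z_j$ is the subset on which $|\partial_jF_z(t,0)|\ge|\gamma|T/8$.

If $|\phi''|\le C$ on $[T/2,T]$, then
$$
|\{t\in[T/2,T]:|\phi(t)|\le2\sigma T^2,\ |\phi'(t)|\ge cT\}|\lesssim_{c,C}\sigma T .
$$
To see this, divide $[T/2,T]$ into $O(1)$ intervals of length at most $cT/(2C)$. On each interval that meets the set, $|\phi'|\ge cT/2$ throughout.

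Apply this to $\phi(t)=F_z(t,0)$ and to $\phi(t)=F_z(0,-t)$. We get $M_1(\mathcal Z_1)\lesssim\sigma T$ and $M_2(\mathcal Z_2)\lesssim\sigma T$. Thus $M_1M_2\lesssim\sigma T^2$ for both sets, and (3.5) finishes the proof. ∎

We now fix $\varepsilon$ so small that Lemma 4 holds and $(y,-S_y)\in\mathcal N$ on $\mathcal O$. In case (III), $\mathcal N$ is any small neighbourhood of $z_0$; inequality (3.5) holds in that case too.

## 4. A wave packet inequality

The following lemma transfers Lemma 5 to operators. It uses the familiar expansion in Gaussian wave packets, as in [CF, KT2].

**Lemma 6.** *Let $h\le T\le t_0$ and $\ell=(hT)^{1/2}$. To each $f\in\mathcal S(\mathbb R^n)$ one can associate $\mathbf f\ge0$ on $\mathbb R^{2n}$, depending only on $f,h,T$, with $\|\mathbf f\|_2\lesssim\|f\|_2$, so that the following holds.*

*Let $t\in[T/2,T]$. Let $a(x,y)$ be smooth, with compact support in $\{(x,y):(t,x,y)\in\mathcal O\}$, and suppose $|\partial^\alpha a|\le C_\alpha\ell^{-|\alpha|}$ for all $\alpha$. Then, for $f,w\in\mathcal S$,*
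$$
(hT)^{-n/2}\Big|\iint e^{iS/h}a(x,y)f(y)\overline{w(x)}\,dx\,dy\Big|\lesssim\int_{Z}\mathbf f(z)\,\mathbf w(\kappa_tz)\,dz,
$$
*where $Z=\{(y,-S_y(t,x,y)):(x,y)\in\operatorname{supp}a\}$.*

*Proof.* Put $x=\ell X$, $y=\ell Y$, $f_\ell(Y)=\ell^{n/2}f(\ell Y)$ and $\phi(X,Y)=S(t,\ell X,\ell Y)/h$. The left side equals
$$
J=\Big|\iint e^{i\phi}a\,f_\ell(Y)\overline{w_\ell(X)}\,dX\,dY\Big| .
$$
In these variables all derivatives of $a$ are bounded. By (2.4), $|\partial^\alpha\phi|\lesssim(h/T)^{|\alpha|/2-1}\le1$ for $|\alpha|\ge2$.

The Gaussian wave packet expansion is
$$
f_\ell(Y)=\iint\tilde f(Y',\eta)\,e^{iY\cdot\eta-|Y-Y'|^2/2}\,dY'd\eta,\qquad\|\tilde f\|_2=c_n\|f\|_2 .
$$
Expand $w_\ell$ in the same way, with parameters $(X',\xi)$. Each pair of packets gives the integral
$$
\iint e^{i\Psi}a\,e^{-|X-X'|^2/2-|Y-Y'|^2/2}\,dX\,dY,\qquad\Psi=\phi+Y\cdot\eta-X\cdot\xi .
$$

The operator $\langle\nabla\Psi\rangle^{-2}(1-i\nabla\Psi\cdot\nabla)$ fixes $e^{i\Psi}$. Its coefficients and all their derivatives are $O(\langle\nabla\Psi\rangle^{-1})$, because the derivatives of $\Psi$ of order at least two are bounded. Repeated integration by parts bounds the last integral by
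$$
C_N\iint_{\operatorname{supp}a}\big\langle(Y-Y',\,-\phi_Y-\eta)\big\rangle^{-N}\big\langle(X-X',\,\phi_X-\xi)\big\rangle^{-N}dX\,dY .
$$

Take $N=2n+1$ and put $f^\sharp=|\tilde f|*\langle\cdot\rangle^{-N}$. Then $\|f^\sharp\|_2\lesssim\|f\|_2$, and
$$
J\lesssim\iint_{\operatorname{supp}a}f^\sharp(Y,-\phi_Y)\,w^\sharp(X,\phi_X)\,dX\,dY .
$$
Set $\mathbf f(y,\eta)=h^{-n/2}f^\sharp(y/\ell,\ell\eta/h)$, which has the same $L^2$ norm as $f^\sharp$. The last integral equals
$$
T^{-n}\iint_{\operatorname{supp}a}\mathbf f(y,-S_y)\,\mathbf w(x,S_x)\,dx\,dy .
$$
By (2.3), the map $(x,y)\mapsto z=(y,-S_y)$ is injective and $(x,S_x)=\kappa_tz$. By (2.4), its Jacobian has size $T^{-n}$. Changing variables proves the lemma. ∎

## 5. The estimate at one time scale

For $\omega$ of bounded variation supported in $[-t_0,t_0]$, let $\|\omega\|_{BV}=\sup|\omega|+\operatorname{Var}_{\mathbb R}\omega$, and define
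$$
W[\omega]=\int\omega(t)U(t)\,dt,\qquad K[\omega]=AW[\omega]A .
$$
From now on, through Section 6, $T$ ranges over $\{2^{-j}t_0:j\ge0\}$. Put
$$
\omega_T=\omega\,\mathbf 1_{\{T/2<|t|\le T\}},\qquad \nu_T=h^{(n-1)/2}T^{(n+3)/2}.
$$

**Proposition 7.** *For $2\le r<4$,*
$$
\|K[\omega_T]\|_{r'\to r}\lesssim T\nu_T^{-2\delta_r}\|\omega\|_{BV}=h^{-(n-1)\delta_r}\,T^{1-(n+3)\delta_r}\|\omega\|_{BV}. \tag{5.1}
$$

*Proof.* Normalize $\|\omega\|_{BV}=1$. By taking adjoints, it suffices to treat positive times. If $T\le h^{1/3}$, then $(hT)^{n/2}\ge\nu_T$, and (5.1) follows from (2.7).

Let $T>h^{1/3}$. Since $\nu_T\le1$, the remainders in (2.1) and (2.5) are harmless. It remains to estimate the operator with kernel
$$
\int_{T/2}^T\omega(t)(ht)^{-n/2}e^{iS(t,x,y)/h}\,b(t,x,y;h)\,dt. \tag{5.2}
$$

**Step 1: decomposition.** Fix $\zeta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Define
$$
\vartheta(x,y)=\begin{cases}\zeta\big(|x-y|/(C_0T^2)\big)&\text{in case (I)},\\ 1&\text{in case (II)},\\ 0&\text{in case (III)}.\end{cases}
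$$
Let $(t,x,y)\in\mathcal O$ with $T/2\le t\le T$. If $(x,y)\in\operatorname{supp}\vartheta$, then $(t,x,y)\in\mathcal O'$. In case (I), if $(x,y)\in\operatorname{supp}(1-\vartheta)$, then $|v|\ge C_0t$.

Let $\sigma_0\le1$ be the smallest power of $2$ with $\sigma_0\ge h^{1/3}/T$. For dyadic $\sigma\in[\sigma_0,1]$ define
$$
\beta_{\sigma_0}(\lambda)=\zeta(\lambda/\sigma_0),\qquad \beta_\sigma(\lambda)=\zeta(\lambda/\sigma)-\zeta(2\lambda/\sigma)\quad(\sigma_0<\sigma<1),\qquad\beta_1(\lambda)=1-\zeta(2\lambda).
$$
If $\sigma_0=1$, use the single function $\beta_1=1$ instead. Then $\sum\beta_\sigma=1$. On $\operatorname{supp}\beta_\sigma$ we have $|\lambda|\le2\sigma$ unless $\sigma=1$, and $|\lambda|\ge\sigma/2$ unless $\sigma=\sigma_0$.

Insert the factor $\vartheta\,\beta_\sigma(G/T^2)$ in (5.2) and call the resulting operator $K_\sigma$. Insert $1-\vartheta$ and call the result $K'$. Then (5.2) is the kernel of $K'+\sum_\sigma K_\sigma$.

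**Step 2: kernel bounds.** We claim that
$$
\|K_\sigma\|_{1\to\infty}\lesssim(hT)^{-n/2}\Big(\frac h{\sigma T}\Big)^{1/2}=\sigma^{-1/2}\,T\nu_T^{-1},\qquad\|K'\|_{1\to\infty}\lesssim T\nu_T^{-1}. \tag{5.3}
$$

Fix $(x,y)\in\operatorname{supp}\vartheta$. By Lemma 4(i), $G$ is monotone on the interval of $t\in[T/2,T]$ with $(t,x,y)\in\mathcal O$. Together with (2.6), this shows that $\omega\,b\,\beta_\sigma(G/T^2)$ has supremum and variation $O(1)$ on that interval.

If $\sigma>\sigma_0$, the integrand is supported in at most two intervals on which $|G|\ge\sigma T^2/2$. On them $|\partial_\tau^2S|\gtrsim\sigma T^5$, by (3.1). Apply van der Corput's lemma in the variable $\tau=1/t$, noting that $|dt/d\tau|\sim T^2$. The kernel is bounded by
$$
C(hT)^{-n/2}\,T^2\Big(\frac h{\sigma T^5}\Big)^{1/2},
$$
as claimed.

If $\sigma=\sigma_0$, then $|G_t|\gtrsim T$ shows that the integrand is supported in a set of measure $O(\sigma_0T)$. This suffices, since $\sigma_0T\sim h^{1/3}\sim(h/(\sigma_0T))^{1/2}$.

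For $K'$, use Lemma 4(ii) and van der Corput's lemma. In case (I), apply it in $t$, with $|S_{tt}|\gtrsim T$. In case (III), apply it in $\tau$, with $|G|\gtrsim1\ge T^2$. This proves (5.3).

**Step 3: $L^2$ bounds.** We claim that
$$
\|K_\sigma\|_{2\to2}\lesssim\sigma^{1/2}T,\qquad\|K'\|_{2\to2}\lesssim T. \tag{5.4}
$$

By (2.6) and Lemma 4(i),
$$
|\partial^\alpha_{x,y}\big(b\,\vartheta\,\beta_\sigma(G/T^2)\big)|\lesssim(\sigma T^2)^{-|\alpha|},\qquad |\partial^\alpha_{x,y}\big(b(1-\vartheta)\big)|\lesssim T^{-2|\alpha|}.
$$
Moreover $T^2\ge\sigma T^2\ge h^{1/3}T\ge(hT)^{1/2}$. So Lemma 6 applies at each $t$, with functions $\mathbf f,\mathbf w$ that do not depend on $t$.

For $z=(y,-S_y)$ we have $G(t,x,y)=F_z(t,0)$. If $\sigma<1$, integration in $t$ and Lemma 5 therefore give
$$
|\langle K_\sigma f,w\rangle|\lesssim\iint_{\mathcal Z}\mathbf f(z)\mathbf w(\kappa_tz)\,dz\,dt\lesssim\sigma^{1/2}T\|f\|_2\|w\|_2 .
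$$
For $K_1$ and $K'$, use (3.5) with $M_1,M_2\le T$ in place of Lemma 5. This proves (5.4).

**Step 4: interpolation.** From (5.3) and (5.4),
$$
\|K_\sigma\|_{r'\to r}\lesssim\sigma^{1/2-2\delta_r}\,T\nu_T^{-2\delta_r},\qquad\|K'\|_{r'\to r}\lesssim T\nu_T^{-2\delta_r}.
$$
For $r<4$ we have $\delta_r<1/4$, so the sum over $\sigma$ is bounded independently of $\sigma_0$. ∎

## 6. Summation and proof of the upper bounds

Put $\tilde\omega(t)=\overline{\omega(-t)}$. The group law for $U$ gives
$$
AW[\omega](AW[\omega])^*=K[\omega*\tilde\omega],\qquad\|\omega*\tilde\omega\|_{BV}\le\|\omega\|_1\|\omega\|_{BV}. \tag{6.1}
$$

**Proposition 8.** *Suppose $\operatorname{supp}\omega\subset[-t_0/2,t_0/2]$ and $\|\omega\|_{BV}\le1$. Then*
$$
\|K[\omega]\|_{L^{q',2}\to L^{q,2}}\lesssim h^{-2s},\qquad\|K[\omega]\|_{r'\to r}\lesssim h^{-2\mu(r)}\quad\Big(2\le r<\frac{2n}{n-2}\Big).
$$

*Proof.* **Off-diagonal estimates.** For $2\le r<q$, the power of $T$ in (5.1) is positive. The function $\omega_T*\tilde\omega_T$ is supported in $[-2T,2T]$ and has $BV$ norm $O(T)$. By (6.1) and (5.1),
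$$
\|K[\omega_T]\|_{2\to r}^2\lesssim\|K[\omega_T*\tilde\omega_T]\|_{r'\to r}\lesssim T\sum_{T'\le2T}T'\nu_{T'}^{-2\delta_r}\lesssim T^2\nu_T^{-2\delta_r}.
$$
The same holds for the adjoint $K[\tilde\omega_T]$.

Since $n\ge2$, we may choose $0<d_1<\delta_q<d_2<1/4$. We have now proved
$$
|\langle K[\omega_T]f,w\rangle|\lesssim T\,\nu_T^{-\delta_{r_1}-\delta_{r_2}}\|f\|_{r_1'}\|w\|_{r_2'} \tag{6.2}
$$
when $(\delta_{r_1},\delta_{r_2})$ is one of the points $(0,0)$, $(d_1,0)$, $(0,d_1)$, $(d_2,d_2)$. By the Riesz–Thorin theorem, (6.2) holds on their convex hull. This hull contains a square $|\delta_{r_i}-\delta_q|\le\epsilon$, $i=1,2$, for some $\epsilon>0$.

**The endpoint.** We use the atomic decomposition as in [KeT]. Let $f^*$ be the decreasing rearrangement of $f$. For $k\in\mathbb Z$ put
$$
f_k=f\,\mathbf 1_{\{f^*(2^k)<|f|\le f^*(2^{k-1})\}},\qquad a_k=2^{k/q'}f^*(2^{k-1}).
$$
Then $f=\sum f_k$ and $\|(a_k)\|_{\ell^2}\sim\|f\|_{q',2}$. The function $f_k$ is nonzero on a set of measure at most $2^k$, so
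$$
\|f_k\|_{r'}\le a_k2^{k(\delta_r-\delta_q)}.
$$
Decompose $w=\sum w_l$ in the same way, with coefficients $b_l$.

Let $k_T=\log_2\nu_T$, and note that $T\nu_T^{-2\delta_q}=h^{-2s}$. Apply (6.2) with $\delta_{r_i}=\delta_q\pm\epsilon$, choosing each sign to give decay. We obtain
$$
|\langle K[\omega_T]f_k,w_l\rangle|\lesssim h^{-2s}a_kb_l\,2^{-\epsilon|k-k_T|}\,2^{-\epsilon|l-k_T|}.
$$
The numbers $k_T$ form an arithmetic progression with step $(n+3)/2$. By Cauchy–Schwarz in $T$ and Schur's test,
$$
|\langle K[\omega]f,w\rangle|\lesssim h^{-2s}\sum_T\Big(\sum_ka_k2^{-\epsilon|k-k_T|}\Big)\Big(\sum_lb_l2^{-\epsilon|l-k_T|}\Big)\lesssim h^{-2s}\|f\|_{q',2}\|w\|_{q',2}.
$$
Duality gives the first estimate. It implies the second for $r=q$.

**The other exponents.** For $r<q$, sum (5.1) over $T$.

Let $q<r<2n/(n-2)$, so that $\delta_q<\delta_r<1/n$. Write $T=h^{1/3}\Lambda$. For the exponent corresponding to a general $\delta$, (2.7) and (5.1) bound the norm of $K[\omega_T]$ by constant multiples of
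$$
h^{\frac13-\frac{4n}3\delta}\Lambda^{1-n\delta}\quad(0\le\delta\le\tfrac12),\qquad h^{\frac13-\frac{4n}3\delta}\Lambda^{1-(n+3)\delta}\quad(0\le\delta<\tfrac14).
$$
At $\delta=\delta_r$ the power of $h$ is $h^{-2\mu(r)}$, and the first bound is summable over $\Lambda\le1$.

For $\Lambda>1$, interpolate between the first bound at $\delta=1/2$ and the second at some $\delta\in(\delta_q,\min(\delta_r,1/4))$. Since $1-n/2\le0$, this gives $h^{-2\mu(r)}\Lambda^{-c}$ with $c>0$, which is also summable. ∎

**Proof of Theorem 2.** By a partition of unity, we may assume that $\tilde\chi=1$ and $p_0=p$ near $\operatorname{supp}\chi$, for a single admissible $z_0$.

The symbol calculus shows that $P_0\chi^w-\chi^wP=O_{L^2\to L^2}(h)$, and that $(1-A)\chi^w$ has kernel $O_{\mathcal S}(h^\infty)$. Also $\chi^w$ is uniformly bounded on every $L^r$, and hence on $L^{q',2}$. So $w=\chi^wu$ satisfies
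$$
(P_0-E)w=\tilde f_1+A\tilde f_2,
$$
where $\tilde f_2=\chi^wf_2$ and
$$
\|\tilde f_2\|_{q',2}\lesssim\|f_2\|_{q',2},\qquad\|\tilde f_1\|_2\lesssim\|f_1\|_2+h\|u\|_2+h\|f_2\|_{q',2}.
$$

Let $t_1=t_0/2$ and $\rho(t)=(1-t/t_1)\mathbf 1_{[0,t_1]}(t)$. Integrating $\frac d{dt}(\rho(t)U(t)w)$ over $(0,t_1)$ and applying $A$ gives
$$
Aw=t_1^{-1}AW[\mathbf 1_{[0,t_1]}]w+\frac ihAW[\rho]\tilde f_1+\frac ihK[\rho]\tilde f_2. \tag{6.3}
$$

By (6.1) and Proposition 8, both operators $AW[\cdot]$ in (6.3) map $L^2$ to $L^{q,2}$ with norm $O(h^{-s})$, and to $L^r$ with norm $O(h^{-\mu(r)})$. Proposition 8 also bounds the last term. Since $w-Aw=O_{\mathcal S}(h^\infty)\|u\|_2$, we obtain (1.3). Taking $f_2=0$, we obtain (1.4). ∎

**The upper bounds in Theorem 1.** Under (a), every point of $\Omega\times\mathbb R^n$ is of type (II) or (III). A localized quasimode equals $\chi^wu$ modulo $O_{H^k}(h^\infty)$ for all $k$, for a suitable $\chi\in C_c^\infty(\Omega\times\mathbb R^n)$. Cut off the coefficients of $P$ outside a large compact subset of $\Omega$ and apply Theorem 2. This proves (b) and the $L^r$ bounds. Clearly (b) implies (c). The implication from (c) to (a) is Proposition 9 below.

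**Proof of Corollary 3.** A function $u$ in the range of the projection satisfies $\|(P-E)u\|_2\le h\|u\|_2$. It also satisfies $u=\phi(P)u$ for a fixed $\phi\in C_c^\infty(\mathbb R)$. By the functional calculus [Z, Ch. 14], $\phi(P)$ is microlocalized in a fixed compact set of phase space. Every point is of type (II) or (III) for the symbol of $P-E_*$. Apply Theorem 2, using finitely many charts in the manifold case. ∎

## 7. Sharpness

### Necessity of condition (a)

**Proposition 9.** *Let $P$ be as in (1.1). Suppose $V(x_0)=0$ and $\langle g\nabla V,\nabla V\rangle(x_0)=0$. Then there is a localized quasimode with*
$$
\|u\|_r\gtrsim h^{\frac1{10}-\frac{3n}5\delta_r},\qquad 2\le r\le\frac{2n}{n-2}.
$$
*In particular, $\|u\|_q\gtrsim h^{-s-\frac1{5(n+3)}}$.*

*Proof.* Take $x_0=0$. If $\nabla V(0)=0$, let $u=h^{-n/4}\phi(x/h^{1/2})$ with $0\ne\phi\in C_c^\infty$. This is a localized quasimode with $\|u\|_r\sim h^{-n\delta_r/2}$, which suffices because $\delta_r\le1/n$.

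Otherwise $dV(0)$ is a nonzero null covector. Complete $-dV(0)$ to a hyperbolic pair, and take the remaining basis covectors orthogonal to this pair. In the corresponding linear coordinates,
$$
p=\xi_1\xi_2+Q(\xi_3,\dots,\xi_n)-x_1+O(|x||\xi|^2+|x|^2), \tag{7.1}
$$
where $Q$ is a quadratic form. Cut off the coefficients of $P$ away from $0$. Define $P_0$ and $U(t)$ as in Section 2, with $z_0=0$ and $E=0$. Formula (2.1) does not require admissibility.

Let $R$ be a large constant, and let $h$ be small depending on $R$. Put
$$
T=h^{1/5}/R,\qquad\ell_1=h/T,\qquad\ell_2=RT^2,\qquad\ell_j=R(hT)^{1/2}\quad(j\ge3).
$$
Choose $\phi\in\mathcal S(\mathbb R)$ with $\|\phi\|_2=1$, $\phi(0)\ne0$ and $\operatorname{supp}\hat\phi\subset[-1,1]$. Define
$$
w(x)=\prod_j\ell_j^{-1/2}\phi(x_j/\ell_j).
$$
Then $Aw=w+O_{\mathcal S}(h^\infty)$. We estimate $\langle U(t)w,w\rangle$ in two ranges of $t$.

*Long times.* Insert (2.1) and write both copies of $w$ through their semiclassical Fourier transforms, in variables $\eta$ and $\xi$. On their supports $|\eta_1|,|\xi_1|\le T$. The phase is $x\cdot(\eta-\xi)-t\psi$, and $\psi_{x_1}$ is close to $-1$.

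For $|t|\ge8T$, the $x_1$-derivative of the phase has size at least $|t|/4$, and its higher $x_1$-derivatives are $O(|t|)$. Each integration by parts in $x_1$ gains $O(h/T)$. Hence
$$
\langle U(t)w,w\rangle=O(h^\infty),\qquad 8T\le|t|\le t_0. \tag{7.2}
$$

*Short times.* For $|t|\le8T$, put $w_t=e^{itx_1/h}w$. The largest spatial scale of $w_t$ is $\ell_2$, and its largest frequency scale is $O(T)$. By (7.1), with constants independent of $R$,
$$
\|(P_0+x_1)w_t\|_2\lesssim\frac h{RT}+\frac h{R^2T}+RT^4+R^2T^4+h\lesssim\frac h{RT}.
$$
Duhamel's formula gives $\|U(t)w-w_t\|_2\lesssim1/R$.

The function $\langle w_t,w\rangle$ vanishes for $|t|>2T$. By Fourier inversion, its integral is $2\pi T|\phi(0)|^2$. Fixing $R$ large, we obtain
$$
\Big|\int_{|t|\le8T}\langle U(t)w,w\rangle\,dt\Big|\gtrsim T. \tag{7.3}
$$

*The quasimode.* Take a real $\rho\in C_c^\infty((-t_0/2,t_0/2))$ equal to $1$ near $0$, and set $u=T^{-1/2}W[\rho]w$. Then $P_0u=-ihT^{-1/2}W[\rho']w$. Expanding the squared norms and using (7.2), we get $\|u\|_2+h^{-1}\|P_0u\|_2\lesssim1$.

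By Egorov's theorem, $u$ is microlocalized in a small neighbourhood of $0$, on which $p_0=p$. After multiplication by a spatial cutoff, which changes it by $O_{\mathcal S}(h^\infty)$, it is therefore a localized quasimode of $P$.

By (7.2) and (7.3), $|\langle u,w\rangle|\gtrsim T^{1/2}$. Also $\|w\|_{r'}\sim(\prod\ell_j)^{\delta_r}\sim h^{3n\delta_r/5}$. Hölder's inequality finishes the proof. ∎

This completes the proof of Theorem 1.

### Optimality of the power and of the Lorentz index

**Proposition 10.** *Let $P=-h^2\Delta-x_1$, let $\chi\in C_c^\infty(\mathbb R^{2n})$ equal $1$ near $0$, and let $1\le b\le\infty$. Suppose that, for all $u\in\mathcal S$ and all small $h$,*
$$
\|\chi^wu\|_{q,b}\le C(h)\,h^{-s}\big(\|u\|_2+h^{-1}\|Pu\|_2\big).
$$
*Then $\liminf_{h\to0}C(h)>0$. If $b<2$, then $C(h)\to\infty$.*

*Proof.* Write $x=(x_1,x')$. Let $\rho\in C_c^\infty(\mathbb R)$ have small support and equal $1$ on $[-c,c]$. For $f\in\mathcal S(\mathbb R^{n-1})$, put
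$$
u(x)=(2\pi h)^{-1/2}h^{-(n-1)/4}\int e^{\frac ih(x_1t-t^3/3)}\rho(t)\,(e^{it\Delta}f)(x'/h^{1/2})\,dt .
$$
Integration by parts shows that $Pu$ is the same expression with $\rho$ replaced by $-ih\rho'$. By Plancherel's theorem, $\|u\|_2+h^{-1}\|Pu\|_2\lesssim\|f\|_2$. For fixed $f$, the family $u$ is microlocalized on
$$
\{x_1=t^2,\ \xi_1=t,\ x'=\xi'=0:\ t\in\operatorname{supp}\rho\},
$$
so $\chi^wu=u+O_{\mathcal S}(h^\infty)$.

The projection $u\mapsto u_+=\mathbf 1_{(0,\infty)}(D_{x_1})u$ is bounded on $L^{q,b}$. It restricts the integral to $t>0$. For $0<x_1<c^2$, stationary phase gives, as $h\to0$,
$$
h^{(n-1)/4}|u_+(x_1,h^{1/2}X)|\to2^{-1/2}|Mf(x_1,X)|,\qquad Mf(x_1,X)=x_1^{-1/4}(e^{i\sqrt{x_1}\Delta}f)(X).
$$
Since $s=\frac{n-1}4-\frac{n-1}{2q}$, rescaling and Fatou's lemma yield
$$
\|\mathbf 1_{\{0<x_1<c^2\}}Mf\|_{q,b}\lesssim\big(\liminf C(h)\big)\|f\|_2, \tag{7.4}
$$
with a constant independent of $f$. This proves the first claim.

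For the second, fix $f\neq0$ with $\hat f\in C_c^\infty(\{1<|\eta|<2\})$. Fix a compact box $B\subset\{0<x_1<c^2\}$ on which $|Mf|$ is bounded below. The dilates $f_\lambda=\lambda^{(n-1)/2}f(\lambda\,\cdot)$ satisfy
$$
Mf_\lambda(x_1,X)=\lambda^{(n+1)/2}Mf(\lambda^4x_1,\lambda X),\qquad\sup_B|Mf_\lambda|\lesssim\min(\lambda,\lambda^{-1})^{(n-1)/2}.
$$
The last bound holds because, on $B$, $|Mf_\lambda|$ is controlled both by $\|\hat f_\lambda\|_1$ and by $\|f_\lambda\|_1$.

Let $f^{(N)}=\sum_{j=1}^Nf_{L^j}$, with $L$ large and fixed. By orthogonality, $\|f^{(N)}\|_2\sim N^{1/2}$. Consider the set where $(L^{4j}x_1,L^jX)\in B$. It has measure $|B|L^{-j(n+3)}$, and the $j$-th term dominates on it, so $|Mf^{(N)}|\gtrsim L^{j(n+1)/2}$ there.

Since $(n+3)/q=(n+1)/2$, the left side of (7.4) for $f^{(N)}$ is $\gtrsim N^{1/b}$. Thus $\liminf C(h)\gtrsim N^{1/b-1/2}$ for every $N$, which proves the second claim. ∎
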